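\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\fa{{\mathfrak a}}
\def\fc{{\mathfrak c}}
\def\ff{{\mathfrak f}}
\def\fp{{\mathfrak p}}
\def\fL{{\mathfrak L}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\Nm{{\rm N}}
\def\Tr{{\rm Tr}}
\def\diag{{\rm diag}}

\title[Hardy's theorem in degree four]{Hardy's theorem in degree four and the spectrum of the adeles class space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the critical part of the spectrum of the adeles class space of a number field $K$. Connes, Consani and Marcolli \cite{CCM} attach to $\A_K/K^*$ a cohomology group whose summands $H^1_\chi$ realize all the zeros of the $L$-functions with Gr\"ossencharakter. The earlier Hilbert space construction of Connes \cite{Co} realizes only the zeros on the critical line. The Riemann Hypothesis says that the two spectra agree, but for general $K$ and $\chi$ it is not even known that the second is nonempty. We prove that {\em every Hecke $L$-function of every quartic field has infinitely many zeros on the critical line}. We prove the same for {\em every cuspidal $L$-function of $\GL_2$ over a quadratic field}, hence for every elliptic curve over a real quadratic field. The results are unconditional, with no restriction on the conductor, the infinity type or the Galois group.

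The problem goes back to Hardy's theorem for the zeta function \cite{Ha}. In degree two it was treated by Wilton \cite{Wi}, Hecke \cite{He}, Chandrasekharan and Narasimhan \cite{CN}, and Epstein, Hafner and Sarnak \cite{EHS}; see also \cite{MSR}. Positive proportions of critical zeros are known in degrees one and two \cite{Se}, \cite{Hf}. We know of no published analogue of Hardy's theorem for a primitive $L$-function of higher degree. Bober, Ge and Milinovich \cite{BGM} recently described the problem as notoriously difficult. In degree three there are results on average over twists \cite{CKLT}. The recent zero-free half-planes \cite{OA}, \cite{Liu} do not produce zeros on the line.

The proof builds on three earlier ideas. The first is that the mean of $|L(\frac12+it)|$ is unbounded. This is due to Ramachandra \cite{Ra} for the zeta function, and we obtain it with a resonator in the manner of \cite{So}. It reduces the problem to showing that the mean of Hardy's function is {\em bounded}. The second is the classical control of theta sums by the height of a symplectic lattice (see \cite{MW}). The third is the method of height functions of Eskin, Margulis and Mozes \cite{EMM}. We need it exactly at the critical exponent, where contraction fails near certain exceptional subspaces, as it does in \cite{EMM2}. The remedy of combining a modified height with an avoidance estimate is taken from W.~Kim \cite{Kim} and Kim and Oh \cite{KO}, who use it for other groups. Our avoidance estimate rests on the theorem of Kleinbock and Margulis \cite{KM}.

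What ties these ideas together is a symmetry special to degree four. The mean of Hardy's function is governed by the phase $2\sqrt{\lambda\Nm(x)}$, where $\Nm$ is the norm and $\lambda$ is in general irrational. For a quartic field, the graph of the gradient of this phase lies on the cone of decomposable $2\times2\times2$ tensors. It is therefore acted upon by $\SL_2^3$, a group which the torus of the field does not reveal. The geometry of this cone is well known (see \cite{Bh}, \cite{Bu}), but its use for zeros of $L$-functions seems to be new.

We begin by reducing the theorem to one estimate for a square root twist. We prove that estimate first over quadratic fields, where the boundedness of cusp forms suffices. We then describe the cone, prove the bound for heights, and deduce the estimate for quartic fields. The last section draws the consequences for the adeles class space and states what the method leaves open.

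\section{A look at Hardy's method}

We write $e(x)=e^{2\pi ix}$. For a number field $K$ we let $K_\infty=K\otimes\R$, with its norm $\Nm$ and trace $\Tr$, and we let $K_\infty^+$ be the identity component of $K_\infty^*$. Estimates involving a test function are meant uniformly on bounded subsets of $C_c^\infty$, that is, on sets with a common compact support and uniformly bounded derivatives of each order. Implied constants may depend on all other fixed data.

\begin{thm}\label{main}
Let $L(s)$ be one of the following:
\begin{enumerate}
\item the $L$-function of a unitary Hecke character $\chi$ of a quartic field;
\item the $L$-function of a unitary cuspidal representation $\pi$ of $\GL_2(\A_F)$, where $F$ is a real or imaginary quadratic field.
\end{enumerate}
For every $\epsilon>0$ and all sufficiently large $T$, there is a zero $\frac12+it$ of $L(s)$ with $T<t<(1+\epsilon)T$. It can be taken of odd order, except possibly when $\chi$ factors through the norm to a quadratic subfield.
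\end{thm}

\subsection{Hardy's function}

We consider series $L(s)=\sum a_nn^{-s}$ with the following properties.
\begin{itemize}
\item[(H1)] The $a_n$ are multiplicative and $\sum_{n\le x}|a_n|\ll x$.
\item[(H2)] $L$ is meromorphic, with at most one pole, on $\Re s=1$, and has polynomial growth in vertical strips. For some integer $q\ge1$ and some $d\in\{2,4\}$, put $\gamma(s)=q^{s/2}\prod_{j=1}^d\Gamma_\R(s+\nu_j)$. Then $\gamma(s)L(s)=\omega\,\overline{\gamma(1-\bar s)L(1-\bar s)}$, with $|\omega|=1$.
\item[(H3)] $\sum_p|a_p|^2/p=\infty$.
\end{itemize}
For large real $t$, Hardy's function
\[
Z(t)=\omega^{-1/2}\,\frac{\gamma(\frac12+it)}{|\gamma(\frac12+it)|}\,L(\tfrac12+it)
\]
is real. Its sign changes are the critical zeros of odd order.

\begin{lem}\label{hyp}
These properties hold for unitary cuspidal representations $\pi$ of $\GL_m$ over a quadratic field, with $m\le2$ and $d=2m$. They also hold, with $d=4$, for unitary Hecke characters of a quartic field with no quadratic subfield.
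\end{lem}

\proof Property (H2) is standard \cite{JL}. Property (H1) follows from the count of ideals and, for $m=2$, from the Rankin--Selberg bound and Cauchy's inequality.

In the quartic case the Galois group is $A_4$ or $S_4$. If the Frobenius of $p$ is a $3$-cycle, then $|a_p|=1$ with finitely many exceptions. So (H3) follows from Chebotarev's theorem.

In the quadratic case let $\sigma$ be the conjugation. The Satake parameters at $\fp$ are at most $\Nm\fp^{7/64}$ in modulus \cite{BB}, so inert primes and higher prime powers contribute $O(1)$ to the following identity. As $s\to1^+$,
\[
\sum_p|a_p|^2p^{-s}=\log|L(s,\pi\times\tilde\pi)|+\log|L(s,\pi\times\tilde\pi^\sigma)|+O(1).
\]
The first $L$-function has a pole at $s=1$, and the second does not vanish there \cite{Sh}.
\endproof

We shall use that, for a sufficiently large constant $A$ and for $t\asymp T$,
\begin{equation}\label{approx}
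L(\tfrac12+it)=\sum_n a_nn^{-1/2-it}\exp(-n/T^A)+O(T^{-1}).
\end{equation}
This follows by moving the integral of $L(\frac12+it+z)\Gamma(z)T^{Az}$ to the line $\Re z=-\frac12$.

\subsection{The lower bound}

\begin{prop}\label{lower}
Assume {\rm (H1)--(H3)}, and let $w\in C_c^\infty(\R_+^*)$ be nonnegative and nonzero. Then $T^{-1}\int|Z(t)|\,w(t/T)\,dt\to\infty$.
\end{prop}

\proof Fix $P$ and set
\[
D(t)=\prod_{p\le P}\Big(1+\frac{\bar a_pp^{it}-a_pp^{-it}}{4\sqrt p}\Big),\qquad
\Pi=\prod_{p\le P}\Big(1+\frac{|a_p|^2}{4p}\Big).
\]
The numerators in $D$ are purely imaginary, so $|D(t)|\le\Pi^{1/2}$. Expand $D$ as a finite sum $\sum b_rr^{it}$ over positive rationals, and insert \eqref{approx} in the integral below. The terms with $n\ne r$ are negligible by partial integration. The terms with $n=r$ give
\[
\int L(\tfrac12+it)D(t)\,w(t/T)\,dt=(\Pi+o(1))\,T\int w .
\]
The lower limit of the quantity in the statement is therefore at least $\Pi^{1/2}\int w$. By (H3), $\Pi$ tends to infinity with $P$.
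\endproof

\subsection{The square root twist}

\begin{prop}\label{crit}
Assume {\rm (H1)--(H3)}. Suppose that, for $w\in C_c^\infty(\R_+^*)$ and $M\geq1$,
\begin{equation}\label{need}
\sum_n a_n\,e\big(-\tfrac d2(n^2/q)^{1/d}\big)\,w(n/M)\ll M^{1/2+1/d}.
\end{equation}
Then, for every $\epsilon>0$, the function $Z$ changes sign in $(T,(1+\epsilon)T)$ for all large $T$.
\end{prop}

\proof By Proposition \ref{lower} it is enough to show that $\int Z(t)w(t/T)\,dt\ll T$. Stirling's formula gives
\[
Z(t)=e^{i\theta(t)}b(t)L(\tfrac12+it),\qquad \theta(t)=\frac t2\log q+\frac{dt}2\log\frac t{2\pi e},
\]
with $b^{(j)}(t)\ll t^{-j}$. The functions $w_1(y)=w(y)b(Ty)$ form a bounded set. Put $M=\sqrt q\,(T/2\pi)^{d/2}$. After inserting \eqref{approx}, we meet the integrals
\[
J(n)=T\int\exp\Big(iTy\Big(\frac d2\log\frac ye-\log\frac nM\Big)\Big)w_1(y)\,dy.
\]
The stationary point is $y=(n/M)^{2/d}$. When $n/M$ lies outside a suitable compact set, $J(n)$ is smaller than any power of $T$. When it lies inside, stationary phase gives
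\[
J(n)=T^{1/2}e\big(-\tfrac d2(n^2/q)^{1/d}\big)w_2(n/M)+O(T^{-1/2}),
\]
with $w_2$ in a bounded set. By \eqref{need} and (H1), the integral of $Z$ is $\ll T^{1/2}M^{1/d}+T^{-1/2}M^{1/2}\ll T$.
\endproof

For $d=2$, condition \eqref{need} is just (H1). For $d=4$, after replacing $\chi$ or $\pi$ by its complex conjugate, it is the case $\lambda=q^{-1/2}$ of
\begin{equation}\label{twist}
\sum_n a_n\,e\big(2\sqrt{\lambda n}\big)\,w(n/M)\ll M^{3/4}.
\end{equation}
Even a loss of $M^\epsilon$ in this estimate would make it useless for our purpose.

To pass from ideals to lattice points, let $\ff$ be an integral ideal of a number field $K$. Let $\mathcal U$ be the group of totally positive units congruent to $1$ modulo $\ff$. By Dirichlet's theorem there is a smooth function $\psi$ on $K_\infty^+$ which is invariant under $\R_+^*$, has compact support modulo $\R_+^*$, and satisfies $\sum_{v\in\mathcal U}\psi(vx)=1$. For any finitely supported function $\Xi$ on the integral ideals prime to $\ff$, we then have
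\begin{equation}\label{unfold}
\sum_\fa \Xi(\fa)=\sum_\fc\ \sum_{x\in(1+\ff\fc^{-1})\cap K_\infty^+}\psi(x)\,\Xi(x\fc),
\end{equation}
where $\fc$ runs through integral representatives of the narrow ray classes modulo $\ff$.

\subsection{A dictionary}

The two proofs of \eqref{twist} run in parallel. In each we write the twist as an average of simpler sums and show that these have square root cancellation.

\medskip
\begin{center}
\begin{tabular}{|c|c|}
\hline
$\GL_2$ over a quadratic field & $\GL_1$ over a quartic field\\ \hline\hline
Linear phases & Quadratic phases\\ \hline
The conic $\Nm(u)=\lambda$ & The variety $\P^1\times\P^1\times\P^1$\\ \hline
Values of a cusp form & Theta sums\\ \hline
Cusp forms are bounded & The height has a bounded moment of order $\frac12$\\ \hline
\end{tabular}
\end{center}

\section{Cusp forms over quadratic fields}

Let $F$ and $\pi$ be as in Theorem \ref{main}, and write $L(s,\pi)=\sum a(\fa)\Nm\fa^{-s}$. We set $a(\fa)=0$ if $\fa$ is not integral. The following is Wilton's bound \cite{Wi} over $F$.

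\begin{lem}\label{wilton}
For a fractional ideal $\fc$ and $\Phi\in C_c^\infty(F_\infty^*)$ we have, uniformly in $u\in F_\infty$,
\[
\sum_{x\in F^*}a(x\fc)\,e(\Tr(xu))\,\Phi(x/X)\ll X.
\]
\end{lem}

\proof The Kirillov model of the smooth vectors of $\pi_\infty$ contains $C_c^\infty(F_\infty^*)$ \cite[\S3]{JS}. By the closed graph theorem, a bounded set of test functions gives a bounded set of smooth vectors. Let $\varphi\in\pi$ have Kirillov function $|\Nm y|^{1/2}\Phi(y)$ at infinity. At the finite places take the translate of the new vector whose Kirillov function at an idele generating $\fa$ is $a(\fa)\Nm\fa^{-1/2}$. Let
\[
g=\begin{pmatrix}X^{-1}&u\\0&1\end{pmatrix}_{\!\infty}\begin{pmatrix}c&0\\0&1\end{pmatrix}_{\!\rm fin},
\]
where $c$ generates $\fc$. The Whittaker expansion shows that the sum equals $X\,\Nm\fc^{1/2}\varphi(g)$. Cusp forms are bounded, and their sup norm is a continuous seminorm on smooth vectors.
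\endproof

\begin{prop}\label{quad}
The estimate \eqref{twist} holds for $L(s,\pi)$ and every $\lambda>0$.
\end{prop}

\proof Apply \eqref{unfold} with $\ff=(1)$, put $X=M^{1/2}$, and replace $\lambda$ by $\lambda\Nm\fc$. We must show that
\begin{equation}\label{qs}
\sum_x a(x\fc)\,\Psi(x/X)\,e\big(2\sqrt{\lambda\Nm x}\big)\ll X^{3/2},
\end{equation}
where $\Psi\in C_c^\infty(F_\infty^+)$. By a partition of unity we may assume that $\Psi$ has small support.

Let $u(\vartheta)=\sqrt\lambda\,(e^\vartheta,e^{-\vartheta})$ if $F$ is real, and $u(\vartheta)=\sqrt\lambda\,e^{i\vartheta}$ if $F$ is imaginary. For $y\in F_\infty^+$, the function $\vartheta\mapsto\Tr(y\,u(\vartheta))$ has a nondegenerate critical point where $y\,u(\vartheta)$ is a positive scalar. The critical value is $2\sqrt{\lambda\Nm y}$. Choose $\phi\in C_c^\infty(\R)$ equal to $1$ near these points, for $y$ in the support of $\Psi$, and vanishing near all other critical points. Stationary phase gives
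\[
\Psi(x/X)\,e\big(2\sqrt{\lambda\Nm x}\big)=X^{1/2}\int\Phi(x/X)\,e\big(\Tr(x\,u(\vartheta))\big)\phi(\vartheta)\,d\vartheta+O(X^{-1}),
\]
where $\Phi$ is $\Psi$ times a fixed smooth function. In \eqref{qs}, the integral contributes $O(X^{3/2})$ by Lemma \ref{wilton}. The error contributes $O(X)$, since $\sum_{\Nm\fa\le M}|a(\fa)|\ll M$.
\endproof

\section{The geometry of the norm phase}\label{geom}

In this section and the next two, $K$ is a quartic field with no quadratic subfield, and $\lambda$ is a positive real algebraic number. We put
\[
f(x)=2\sqrt{\lambda\Nm x},\qquad x\in K_\infty^+.
\]
The gradient of $f$ for the trace form is $\nabla f(x)=\sqrt{\lambda\Nm x}\,/x$.

\subsection{The cone}

Let $V=K\oplus K$, a symplectic space over $\Q$ with the form $\Tr(x\xi'-x'\xi)$. The embeddings of $K$ give coordinates $x_i,\xi_i$ on $V_\C$. The points $(x,\nabla f(x))$ lie on the cone $C\subset V_\C$ defined as the closure of the irreducible four-dimensional set
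\[
x_1\xi_1=x_2\xi_2=x_3\xi_3=x_4\xi_4=t\neq0,\qquad t^2=\lambda\,x_1x_2x_3x_4 .
\]

\begin{lem}\label{cube}
There is a symplectic isomorphism $V_\C\simeq\C^2\otimes\C^2\otimes\C^2$, defined over $\bar\Q$, which takes $C$ to the cone of decomposable tensors.
\end{lem}

\proof Let $p_\varepsilon$, for $\varepsilon\in\{\pm\}^3$, be the coordinates in the basis $e_\pm\otimes e_\pm\otimes e_\pm$. Let $\varepsilon(1),\dots,\varepsilon(4)$ be $(+++)$, $(+--)$, $(-+-)$, $(--+)$. With $\varrho^4=1/\lambda$, set
\[
x_i=\varrho\,p_{\varepsilon(i)},\qquad \xi_i=\varrho^{-1}p_{-\varepsilon(i)}.
\]
The form $\det\otimes\det\otimes\det$ becomes $\sum(x_i\xi_i'-x_i'\xi_i)$. For a decomposable tensor the products $p_\varepsilon p_{-\varepsilon}$ have a common value $t$, and $\prod_ip_{\varepsilon(i)}=t^2$. So the decomposable tensors lie in $C$. Both cones are irreducible of dimension four.
\endproof

Let $G$ be the image of $\SL_2^3$. It is the identity component of the stabilizer of $C$ in ${\rm Sp}(V_\C)$, so it is defined over $\bar\Q\cap\R$. Its flag variety is $\P(C)=(\P^1)^3$, which contains the real points $\ell_x=\R\,(x,\nabla f(x))$.

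Fix one such point $\ell$. Its stabilizer is a real Borel subgroup. Choose a real maximal torus in it, and let $U$ be the unipotent radical of the opposite Borel subgroup. Complex conjugation preserves at least one of the three factors, which we number first. After changing bases in the factors, $\ell$ is spanned by $e_-\otimes e_-\otimes e_-$, and the elements
\[
a(Y)=\begin{pmatrix}Y&0\\0&Y^{-1}\end{pmatrix}^{\otimes3},\qquad
n(u)=\bigotimes_{i=1}^3\begin{pmatrix}1&u_i\\0&1\end{pmatrix}
\]
belong to $G(\R)$. Here $Y>0$ and $u_1$ is real, and either $u_2,u_3$ are real or $u_3=\bar u_2$, according to the real form. Thus $U(\R)\simeq\R^3$ and $a(Y)n(u)a(Y)^{-1}=n(Y^2u)$.

Let $T_\ell$ be the tangent space to $C$ along $\ell$. The flag $\ell\subset T_\ell\subset\ell^\perp$ is the filtration by the weights $-3,-1,1,3$ of $a(Y)$. So, for $Y\geq1$,
\begin{equation}\label{flag}
\|a(Y)v\|\asymp Y^{-3}\|v\|+Y^{-1}d(v,\ell)+Y\,d(v,T_\ell)+Y^3d(v,\ell^\perp),
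\end{equation}
where $d$ is the distance for a fixed Euclidean norm.

\subsection{Isotropic subspaces}

The Pl\"ucker vector of an isotropic subspace of dimension $k$ lies in the primitive part $W_k$ of $\bigwedge^kV$. For $k=1,2,3,4$, this space has dimension $8,27,48,42$. Write $(m_1,m_2,m_3)$ for the representation $S^{m_1}\otimes S^{m_2}\otimes S^{m_3}$. Then
\begin{equation}\label{dec}
\begin{aligned}
W_1&=(1,1,1), & W_2&=(2,2,0)\oplus(2,0,2)\oplus(0,2,2),\\
W_4&=W'\oplus W'', & W_3&=(3,1,1)\oplus(1,3,1)\oplus(1,1,3),\\
W'&=(2,2,2), & W''&=(4,0,0)\oplus(0,4,0)\oplus(0,0,4).
\end{aligned}
\end{equation}
Indeed, the isotropic coordinate subspaces stable under $U$ give highest weight vectors of these weights, and the dimensions add up. The spaces $W'$ and $W''$ are defined over $\bar\Q\cap\R$. We write $p'$ for the component in $W'$ of $p\in W_4$.

The next lemma is where the hypothesis on $K$ enters.

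\begin{lem}\label{norat}
If $p$ is the Pl\"ucker vector of a Lagrangian subspace defined over $\Q$, then $p'\neq0$.
\end{lem}

\proof Let $\mathcal Z$ be the intersection of the Lagrangian Grassmannian with $\P(W'')$. Each irreducible component of $\mathcal Z$ is closed and $G$-stable, so it contains a highest weight line of $W''$. Up to the order of the factors, that line is the point $e_+\otimes\C^2\otimes\C^2$, of weight $4$ for the first factor. Tangent vectors to the Grassmannian at this point have weight $2$, and the corresponding weight space of $W''$ has dimension one. So the component is the curve formed by the subspaces $v\otimes\C^2\otimes\C^2$.

In the coordinates of Lemma \ref{cube}, and up to renumbering, such a subspace is
\[
\xi_1=ux_2,\quad \xi_2=ux_1,\quad \xi_3=\lambda x_4/u,\quad \xi_4=\lambda x_3/u,
\]
or one of the limits of these as $u\to0$ or $u\to\infty$. It determines the partition $\{1,2\},\{3,4\}$. For $u\ne0,\infty$, the blocks are the pairs $\{i,j\}$ with $\xi_i$ proportional to $x_j$ on the subspace. For the limits, the indices $i$ with $\xi_i=0$ form a block. If the subspace were rational, the Galois group would preserve this partition. Then $K$ would have a quadratic subfield.
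\endproof

\subsection{Contraction}

Let $B=[-1,1]^3$ in real coordinates on $U(\R)$.

\begin{lem}\label{contr}
There is $\eta_0>0$ with the following property. Let $|s-\frac12|\le\eta_0$. Let $W$ be one of $W_1,W_2,W_3,W'$, or let $W=W_4$ and $s<\frac12$. Then
\[
\sup_{v\in W,\ \|v\|=1}\ \int_B\|a(R)n(u)v\|^{-s}\,du\longrightarrow0\qquad(R\to\infty).
\]
\end{lem}

\proof By passing to the largest component of $v$, we may assume that $W_\C$ is a single representation $(m_1,m_2,m_3)$ from \eqref{dec}. We integrate successively over two blocks. One is the first factor, for which we put $D=m_1$. The other consists of the last two factors, for which we put $D=m_2+m_3$. While treating one block, we regard the representation of the other as a multiplicity space.

A block with $D=0$ acts trivially, so let $D>0$ and $\|v\|=1$. Let $P(u)$ be the component of $n(u)v$ along the highest weight vector of the block. It is a vector valued polynomial of degree at most $D$, whose coefficients have norm $\asymp1$. Up to nonzero constants, the components of $n(u)v$ of weight $D-2j$ are the Taylor coefficients of order $j$ of $P$ at $u$. With $\delta=R^{-2}$, this gives
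\[
\|a(R)n(u)v\|\asymp R^D\rho(u),\qquad \rho(u)=\sup_{|u'-u|\le\delta}\|P(u')\|\gg\delta^D .
\]
By the Remez inequality \cite{BG}, the set where $\rho\le\tau$ has measure $O(\tau^{1/D})$. A dyadic decomposition in $\tau$ bounds the integral over the block by
\begin{equation}\label{block}
O\big((R^{-Ds}+R^{Ds-2})\log R\big).
\end{equation}
At $s=\frac12$ this saves $R^{1/2}$ for $D=1,2,3$ and loses nothing for $D=4$, apart from the logarithm. For $s$ near $\frac12$, this settles every representation in \eqref{dec} except $(0,2,2)$ and the constituents of $W''$. For the latter, \eqref{block} tends to zero when $s<\frac12$.

For $(0,2,2)$ we have $P=c\,u_2^2u_3^2+\cdots$. Suppose that $\rho(u)\le\delta^{15/4}$. Then the Taylor coefficients at $u$ of order at most three are $O(\delta^{3/4})$, which forces $|c|\asymp1$. Those of order three are $2cu_2$ and $2cu_3$ up to additive constants. So such points $u$ lie in a disc of area $O(\delta^{3/2})$, and they contribute $O(R^{4s-3})$. The dyadic decomposition bounds the contribution of the remaining points by $O(R^{-4s}\delta^{\frac{15}4(\frac14-s)}\log R)$. At $s=\frac12$ the two exponents of $R$ are $-1$ and $-\frac18$, so both are negative for $s$ near $\frac12$.
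\endproof

\section{Heights of symplectic lattices}

Let $\Lambda\subset V$ be a lattice which is self-dual for the symplectic form. We consider the lattices $\Lambda'=g\Lambda$, with $g\in G(\R)$. Let $\mu_1\le\dots\le\mu_8$ be the successive minima of $\Lambda'$. Let $\alpha_k(\Lambda')$ be the largest value of $\|p_\Delta\|^{-1}$, where $p_\Delta$ is the Pl\"ucker vector of a primitive sublattice $\Delta$ of rank $k$. We put $\alpha=\alpha_4$ and $\alpha_0=1$.

We use the following facts from the geometry of numbers \cite{Ca}. By Minkowski's theorem, $\alpha_k\asymp(\mu_1\cdots\mu_k)^{-1}$. By self-duality, $\mu_i\mu_{9-i}\asymp1$. Hence $\alpha_5\asymp\alpha_3$, and
\begin{equation}\label{count}
\sum_{v\in\Lambda'}(1+\|v\|)^{-9}\ll\prod_i\max(1,\mu_i^{-1})\asymp\alpha(\Lambda').
\end{equation}
Let $\Delta_k$ be the primitive sublattice spanned by vectors realizing the first $k$ minima. Any other primitive sublattice $\Delta$ of rank $k$ has $k$-th minimum at least $\mu_{k+1}$, so
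\begin{equation}\label{gap}
\|p_\Delta\|\gg(\mu_{k+1}/\mu_k)\,\alpha_k^{-1}.
\end{equation}
If $\mu_k$ is small enough, then $\Delta_k$ is isotropic, because the form is integral on $\Lambda'$.

The aim of this section is the following result.

\begin{thm}\label{height}
We have $\displaystyle\sup_{Y\ge1}\int_{B/2}\alpha\big(a(Y)n(u)\Lambda\big)^{1/2}du<\infty$.
\end{thm}

The exponent $\frac12$ is the one at which Lemma \ref{contr} fails for $W''$. So we first show that Lagrangian sublattices of small covolume seldom come close to $W''$.

\subsection{Avoidance}

Let $\beta(\Lambda')$ be the largest value of $\|p'\|^{-1}$, where $p$ runs through the Pl\"ucker vectors of primitive Lagrangian sublattices of $\Lambda'$ with $\|p\|\le1$. We put $\beta=0$ if there are none. By Lemma \ref{norat}, $\beta$ is finite.

We use the theorem of Kleinbock and Margulis \cite[Theorem 5.2]{KM} in the following form. Let $\Gamma$ be a lattice in a Euclidean space $\mathcal W$, and let $h:\R^3\to\GL(\mathcal W)$ be polynomial of bounded degree. Suppose that $\sup_{u\in B}\|h(u)\sigma\|\ge1$ for the Pl\"ucker vector $\sigma$ of every nonzero primitive sublattice of $\Gamma$. Then the set of $u\in2B$ for which $h(u)\Gamma$ has a nonzero vector of norm at most $\epsilon$ has measure $O(\epsilon^{\gamma_0})$. Here $\gamma_0>0$ and the implied constant do not depend on $h$.

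We also use Liouville's inequality. If $\Pi$ is a linear map with algebraic coefficients and $v$ runs through a lattice of rational vectors, then either $\Pi v=0$ or $\|\Pi v\|\gg\|v\|^{-A}$, for some constant $A$.

\begin{prop}\label{avoid}
There is $\kappa>0$ such that $\displaystyle\sup_{Y\ge1}\int_{2B}\beta\big(a(Y)n(u)\Lambda\big)^\kappa du<\infty$.
\end{prop}

\proof Let $W_0$ be the largest $G$-stable subspace of $W''$ which is defined over $\Q$. Put $\mathcal W=W_4/W_0=W'\oplus(W''/W_0)$, with a norm making the two summands orthogonal. Let $\Gamma$ be the image in $\mathcal W$ of $W_4\cap\bigwedge^4\Lambda$. For $0<\tau\le1$, let $D_\tau$ act by $\tau^{-1}$ on $W'$ and by $1$ on $W''/W_0$.

We claim that there is $c>0$ such that, whenever $\tau\ge Y^{-c}$,
\begin{equation}\label{claim}
\sup_{u\in B}\|D_\tau\,a(Y)n(u)\sigma\|\gg\tau^{-1}
\end{equation}
for the Pl\"ucker vector $\sigma$ of every nonzero primitive sublattice of $\Gamma$.

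Suppose first that $\sigma$ is not fixed by $G$. Let $\sigma_1\ne0$ be its projection to the sum of the nontrivial isotypic components. This projection is defined over $\bar\Q$. Looking at highest weight coordinates, and using Liouville's inequality, we get
\[
\sup_{u\in B}\|a(Y)n(u)\sigma\|\gg\|\sigma\|+Y\|\sigma_1\|\gg\|\sigma\|+Y\|\sigma\|^{-A}\gg Y^{1/(A+1)}.
\]
Since $D_\tau$ does not decrease norms, \eqref{claim} follows with $c=1/(A+1)$.

Suppose next that $\sigma$ is fixed by $G$. The corresponding subspace is then rational and $G$-stable. By the maximality of $W_0$, it is not contained in $W''/W_0$. Since $W'$ is irreducible and does not occur in $W''$, the subspace contains $W'$. Hence $D_\tau\sigma=\tau^{-27}\sigma$, and \eqref{claim} follows again.

As $\dim\mathcal W\le42$, the theorem of Kleinbock and Margulis applies to
\[
h(u)=C\,\tau^{1/42}D_\tau\,a(Y)n(u),
\]
for a large constant $C$. If $\beta(a(Y)n(u)\Lambda)\ge\tau^{-1}$, then $h(u)\Gamma$ contains a vector of norm $O(\tau^{1/42})$, which is nonzero by Lemma \ref{norat}. So, for all $0<\tau\le1$, the set where $\beta\ge\tau^{-1}$ has measure
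\[
O\big(\max(\tau,Y^{-c})^{\gamma_0/42}\big).
\]
Finally, $a(Y)^{\pm1}$ has norm $O(Y^6)$ on $W_4$. Lemma \ref{norat} and Liouville's inequality therefore give $\beta\ll Y^{A'}$ on $2B$, for some constant $A'$. Summing over dyadic $\tau$ proves the result when $\kappa$ is small enough.
\endproof

\subsection{A random walk}

We now fix the parameters. Take $\eta>0$ so small that the numbers
\[
e_0=0,\quad e_1=2-8\eta,\quad e_2=2-4\eta,\quad e_3=e_5=2-\eta,\quad e_4=2+\eta
\]
satisfy $|e_k^{-1}-\frac12|\le\eta_0$ for $1\le k\le4$, and $\eta<\frac1{12}$. For these $k$ we have
\begin{equation}\label{concave}
e_k>e_{k-1},\qquad 2e_k>e_{k-1}+e_{k+1}.
\end{equation}
Put $s_2=\frac12+\eta_0$. For a small $b>0$, define $s_1$ by
\begin{equation}\label{holder}
\frac{1/2-b}{s_1}+\frac b{s_2}=1 .
\end{equation}
Then $s_1<\frac12$. We take $b$ so small that $s_1\ge\frac12-\eta_0$ and $2b/\eta\le\kappa$.

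Let $u$ be uniformly distributed in $B$, and write $g_u=a(R)n(u)$. By Lemma \ref{contr} we can fix $R\ge2$ such that
\begin{equation}\label{eighth}
\E\,\|g_uv\|^{-s}\le\tfrac18\|v\|^{-s}
\end{equation}
for $(W,s)$ equal to any of $(W_k,1/e_k)$, $(W_4,s_1)$ and $(W',s_2)$, and all nonzero $v\in W$.

For independent copies $u^{(1)},u^{(2)},\dots$ of $u$, set
\[
\Lambda_j=g_{u^{(j)}}\cdots g_{u^{(1)}}\Lambda=a(R^j)\,n\Big(\sum_{i\le j}R^{-2(i-1)}u^{(i)}\Big)\Lambda .
\]
For $j\ge1$, the argument of $n$ has a density which is at most $\frac18$, is supported in $2B$, and equals $\frac18$ on $B/2$. So Proposition \ref{avoid} bounds $\E\,\beta(\Lambda_j)^\kappa$. For the same reason, Theorem \ref{height} will follow once we bound $\E\,\alpha(\Lambda_j)^{1/2}$.

\begin{lem}\label{rank3}
We have $\sup_j\E\,\alpha_3(\Lambda_j)^{1/(2-\eta)}<\infty$.
\end{lem}

\proof Put $\phi(\Lambda')=\max_{1\le k\le4}\alpha_k(\Lambda')^{1/e_k}$. It is enough to prove that
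\begin{equation}\label{drift}
\E\,\phi(g_u\Lambda')\le\tfrac12\phi(\Lambda')+O(1).
\end{equation}
The elements $g_u^{\pm1}$ are bounded, so we may assume that $\phi=\phi(\Lambda')$ is large.

Suppose that $\phi(g_u\Lambda')$ is attained at $g_u\Delta$, where $\Delta\subset\Lambda'$ has rank $k$. Then $\|p_\Delta\|^{-1}\asymp\alpha_k\asymp\phi^{e_k}$, with all quantities referring to $\Lambda'$. We also have $\alpha_{k\pm1}\ll\phi^{e_{k\pm1}}$. Therefore
\[
\mu_k^{-1}\asymp\frac{\alpha_k}{\alpha_{k-1}}\gg\phi^{e_k-e_{k-1}},\qquad
\frac{\mu_{k+1}}{\mu_k}\asymp\frac{\alpha_k^2}{\alpha_{k-1}\alpha_{k+1}}\gg\phi^{2e_k-e_{k-1}-e_{k+1}}.
\]
Both quantities are large, by \eqref{concave}. So $\Delta_k$ is isotropic, and \eqref{gap} forces $\Delta=\Delta_k$. It follows that $\phi(g_u\Lambda')$ is at most the sum of the $\|g_up_{\Delta_k}\|^{-1/e_k}$, taken over those $k\le4$ for which $\Delta_k$ is isotropic. Now \eqref{eighth} gives \eqref{drift}.
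\endproof

\subsection{The critical exponent}

\proof[Proof of Theorem \ref{height}]
Fix $\epsilon_0>0$, small in terms of $R$. If $\mu_4(\Lambda')\le\epsilon_0$, then $\Delta_4$ is Lagrangian and $p=p_{\Delta_4}$ has norm at most $1$. In this case we put
\[
H(\Lambda')=\|p\|^{-1/2+b}\,\|p'\|^{-b}.
\]
Otherwise we put $H(\Lambda')=0$. In the first case $H\gg\alpha^{1/2}$, and in the second $\alpha\asymp\alpha_3$. So
\[
\alpha^{1/2}\ll H+\alpha_3^{1/2},
\]
and by Lemma \ref{rank3} it remains to bound $\E\,H(\Lambda_j)$.

Suppose that $\mu_4(\Lambda_j)\le\epsilon_0$. Then $\mu_5/\mu_4\gg\epsilon_0^{-2}$, so $g_u$ carries the sublattice $\Delta_4$ of $\Lambda_j$ to that of $g_u\Lambda_j$. The projection $p\mapsto p'$ commutes with $G$. By H\"older's inequality with the exponents \eqref{holder}, and by \eqref{eighth}, the conditional expectation of $H(\Lambda_{j+1})$ is at most
\[
\big(\E\|g_up\|^{-s_1}\big)^{(1/2-b)/s_1}\big(\E\|g_up'\|^{-s_2}\big)^{b/s_2}\le\tfrac18H(\Lambda_j).
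\]

Suppose that $\mu_4(\Lambda_j)>\epsilon_0$. Then $\mu_4(\Lambda_{j+1})\gg1$, so that $\alpha\asymp\alpha_3$ for $\Lambda_{j+1}$. Hence
\[
H(\Lambda_{j+1})\ll\alpha_3(\Lambda_{j+1})^{1/2}\beta(\Lambda_{j+1})^b.
\]
The expectation of the right side is at most
\[
\big(\E\,\alpha_3(\Lambda_{j+1})^{1/(2-\eta)}\big)^{1-\eta/2}\big(\E\,\beta(\Lambda_{j+1})^{2b/\eta}\big)^{\eta/2}.
\]
This is bounded, by Lemma \ref{rank3} and Proposition \ref{avoid}.

Adding the two cases gives $\E\,H(\Lambda_{j+1})\le\frac18\E\,H(\Lambda_j)+O(1)$. Since $H(\Lambda)$ is finite by Lemma \ref{norat}, the theorem follows.
\endproof

\section{Theta sums and quartic fields}

We now cut the sum with phase $f$ into thin cones, on each of which it is a theta sum.

\begin{thm}\label{lattice}
Let $\fL$ be a lattice in $K$, let $x_0\in K$, and let $\Psi\in C_c^\infty(K_\infty^+)$. Then
\[
S=\sum_{x\in x_0+\fL}\Psi(x/X)\,e(f(x))\ll X^3 .
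\]
\end{thm}

\proof Let $\fL^\vee$ be the dual of $\fL$ for the trace form, and put $\Lambda=\fL\oplus\fL^\vee$. Put $Y=X^{1/3}$, which we may assume to be large. By a partition of unity we may also assume that $\Psi$ is supported close to a point $x_*$. We apply \S\ref{geom} with $\ell=\ell_{x_*}$.

Let $S^3$ be the unit sphere of a Euclidean norm on $K_\infty$. For $z\in S^3$ near $x_*/\|x_*\|$, define $u(z)\in B/2$ by $n(u(z))\ell_z=\ell$. The group $U$ acts simply transitively on the open cell containing $\ell$, and $z\mapsto\ell_z$ is an immersion. So $z\mapsto u(z)$ is a diffeomorphism onto a neighborhood of $0$.

Take a nonnegative radial function $\zeta\in C_c^\infty(K_\infty)$ with $\zeta(0)>0$, and set
\[
S_z=\sum_{x\in x_0+\fL}\Psi(x/X)\,\zeta\big(Y^2(x/\|x\|-z)\big)\,e(f(x)).
\]
The integral of the new factor over $z\in S^3$ is independent of $x$ and is $\asymp Y^{-6}$. Hence
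\begin{equation}\label{avg}
S\ll Y^6\int_{S^3}|S_z|\,dz,
\end{equation}
where only $z$ near $x_*/\|x_*\|$ contribute.

Let $\mathcal H$ be the derivative of $\nabla f$ at $z$, and put $Q(x)=\frac12\Tr(x\cdot\mathcal Hx)$. Since $f$ is homogeneous of degree two, $\mathcal Hz=\nabla f(z)$ and $Q(z)=f(z)$. So $f-Q$ vanishes to third order at $z$. Let $\mathcal A$ act by $Y^3$ on $\R z$ and by $Y$ on its orthogonal complement. Write $x=\mathcal A(rz+y)$, with $y$ orthogonal to $z$. On the support of $S_z$ we have $r\asymp1$ and $y\ll1$, and
\[
(f-Q)(x)=Y^6r^2\,(f-Q)(z+Y^{-2}y/r).
\]
This function has bounded derivatives of each order in $(r,y)$, and so do the two cutoffs. Therefore
\[
S_z=\sum_{x\in x_0+\fL}\Phi(\mathcal A^{-1}x)\,e(Q(x)),
\]
where $\Phi$ stays in a bounded subset of $C_c^\infty(K_\infty)$.

Expand $|S_z|^2$ as a sum over pairs $(x+h,x)$, and apply Poisson summation in $x$. Since $\det\mathcal A=Y^6$, we obtain
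\[
|S_z|^2\ll Y^6\sum_{(h,k)\in\Lambda}\big(1+\|\mathcal A^{-1}h\|+\|\mathcal A^*(k-\mathcal Hh)\|\big)^{-9},
\]
where $\mathcal A^*$ is the adjoint for the trace form. With $k'=k-\mathcal Hh$, we have
\begin{equation}\label{norm}
\|\mathcal A^{-1}h\|+\|\mathcal A^*k'\|\asymp Y^{-3}\|h\|+Y^{-1}d(h,\R z)+Y\|k'\|+Y^3|\Tr(zk')|.
\end{equation}
In the coordinates $(h,k')$, the line $\ell_z$ is $\R(z,0)$. The tangent space to $C$ along it is given by $k'=0$, and $\ell_z^\perp$ is given by $\Tr(zk')=0$. The bounded element $n(u(z))$ preserves $C$ and the symplectic form, so it carries this flag to the flag at $\ell$. By \eqref{flag}, the quantity \eqref{norm} is $\asymp\|a(Y)n(u(z))(h,k)\|$. Then \eqref{count} gives
\[
|S_z|\ll Y^3\,\alpha\big(a(Y)n(u(z))\Lambda\big)^{1/2}.
\]
Inserting this in \eqref{avg} and using Theorem \ref{height}, we get $S\ll Y^9=X^3$.
\endproof

\begin{cor}\label{quart}
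The estimate \eqref{twist} holds for every unitary Hecke character $\chi$ of $K$ and every algebraic $\lambda>0$.
\end{cor}

\proof Apply \eqref{unfold} with $\ff$ the conductor of $\chi$. For the elements $x$ which occur we have $\chi(x\fc)=\chi(\fc)\chi_\infty(x)^{-1}$. Put $X=M^{1/4}$. Up to a factor of modulus one, the inner sum is then the sum of Theorem \ref{lattice}, with
\[
x_0=1,\qquad \fL=\ff\fc^{-1},\qquad \Psi(y)=\psi(y)\chi_\infty(y)^{-1}w(\Nm\fc\cdot\Nm y),
\]
and with $\lambda\Nm\fc$ in place of $\lambda$.
\endproof

\section{Zeros and the adeles class space}

\proof[Proof of Theorem \ref{main}]
For a cuspidal representation over a quadratic field, combine Lemma \ref{hyp} with Propositions \ref{crit} and \ref{quad}. For a character of a quartic field with no quadratic subfield, use Corollary \ref{quart} in place of Proposition \ref{quad}.

Now let $K$ contain a quadratic field $F$. Suppose that $\chi$ does not factor through $\Nm_{K/F}$. Then automorphic induction \cite[\S12]{JL} gives a unitary cuspidal representation $\pi$ of $\GL_2(\A_F)$ with $L(s,\pi)=L(s,\chi)$, and we are in the first case.

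Suppose finally that $\chi=\chi_0\circ\Nm_{K/F}$. Then $L(s,\chi)=L(s,\chi_0)L(s,\chi_0\chi_{K/F})$, where $\chi_{K/F}$ is the quadratic character of $K/F$. Proposition \ref{crit} with $d=2$ gives the required zeros of the first factor. The second factor has no pole on the critical line.
\endproof

Connes \cite[Theorem 1]{Co} shows that, for weight $\delta>1$, the generator of the scaling action on the $\chi$-part of his Hilbert space has discrete spectrum. This spectrum consists of the ordinates of the critical zeros of the $L$-function of $\chi$. We obtain the following.

\begin{cor}
Let $K$ be a quartic field. For every character $\chi$ of the group of idele classes of norm one, the $\chi$-part of the Hilbert space of \cite{Co} is infinite dimensional. Infinitely many of the zeros realized on $H^1_\chi(\A_K/K^*,C_K)$ in \cite{CCM} lie on the critical line.
\end{cor}

Elliptic curves over real quadratic fields are modular \cite{FLS}, and class field theory turns monomial Artin representations into Hecke characters. This gives two further consequences.

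\begin{cor}
\begin{enumerate}
\item The Hasse--Weil $L$-function of an elliptic curve over a real quadratic field has infinitely many zeros of odd order on the line $\Re s=1$.
\item The Artin $L$-function of a four-dimensional monomial representation of ${\rm Gal}(\bar\Q/\Q)$ has infinitely many zeros on the line $\Re s=\frac12$. An example is $\zeta_{\Q(2^{1/5})}(s)/\zeta(s)$.
\end{enumerate}
\end{cor}

\begin{rem}{\rm
Theorem \ref{main} shows that the number of critical zeros up to height $T$, divided by $\log T$, tends to infinity. It gives neither a power of $T$ nor a positive proportion. We have not treated cubic fields or general cusp forms on $\GL_4$.

For a field of degree $n$, the decomposition of \S6 has about $X^{2(n-1)/3}$ thin cones, each with about $X^{(n+2)/3}$ lattice points. Square root cancellation in each cone would give $X^{(5n-2)/6}$, whereas Hardy's method needs $X^{n/2+1}$. The two exponents agree exactly when $n=4$. In higher degree this approach would require cancellation between different cones.}
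\end{rem}

\end{document}
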